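\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\rmd}{\textsc{Reed--Muller Decoding}}

\begin{document}

\title{Maximum-likelihood decoding of Reed--Muller codes is NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \rmd{} problem we are given the complete truth table of a function $w\colon\F_2^m\to\F_2$, and we ask for its Hamming distance to the nearest polynomial of degree at most $r$. This is maximum-likelihood decoding of the binary code $\RM(r,m)$ of length $N=2^m$. We prove that the problem is NP-complete under deterministic many-one reductions, already for $r=\lfloor m/2\rfloor$. Assuming the Exponential Time Hypothesis (ETH), we also show that for every fixed $r\ge2$ it cannot be solved in time $2^{o(m^r)}$. Thus trying all codewords is optimal up to the constant in the exponent. Finally, we exclude running time $N^{o(\log N)}$, again under ETH, for every choice of orders with $2\le r\le m-C$, where $C$ is an absolute constant. The reductions adapt the addressing scheme that Cygan, Marx, Pilipczuk and Pilipczuk used in lower bounds for hitting subgraphs in graphs of bounded treewidth.
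\end{abstract}

\section{Introduction}\label{sec:intro}

Finding the codeword nearest to a received word is the basic computational task of coding theory. Berlekamp, McEliece and van Tilborg~\cite{BMT} proved in 1978 that it is NP-hard when an arbitrary linear code is part of the input. Their theorem leaves open whether the algebraic structure of the classical codes makes the task easier.

Few hardness results concern specific codes. Bruck and Naor~\cite{BN} designed a sequence of codes that is hard to decode even after unlimited preprocessing. Guruswami and Vardy~\cite{GV} proved NP-hardness for Reed--Solomon codes, and Gandikota, Ghazi and Grigorescu~\cite{GGG} extended this to smaller decoding radii. In both proofs the field is exponentially large and the evaluation points depend on the instance. For Reed--Solomon codes over small fields, Cheng and Wan~\cite{CW} gave a reduction from discrete logarithms.

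Here we settle the question for binary Reed--Muller codes. Such a code is determined by two integers, so a reduction has to place the entire instance in the received word.

\paragraph{Studied problem and motivation}
The code $\RM(r,m)$ consists of the truth tables of all polynomials of degree at most $r$ in $m$ variables over $\F_2$. It has length $N=2^m$ and minimum distance $d=2^{m-r}$. We call $r$ its \emph{order} and $m-r$ its \emph{co-order}. An instance of \rmd{} consists of integers $m,r,k$ and a word $w$ of length $2^m$. The question is whether some codeword of $\RM(r,m)$ differs from $w$ in at most $k$ positions.

These codes achieve capacity under maximum-likelihood decoding~\cite{AS}, and decoders for them have been studied since 1954; see the survey~\cite{ASY}. Reed's algorithm~\cite{Reed} handles $k<d/2$. For unrestricted $k$, polynomial-time algorithms are known for $r\le1$, by the fast Hadamard transform~\cite{MS}, and for $r\ge m-3$, by work of Seroussi and Lempel~\cite{SL}. In cryptography the distance from $w$ to $\RM(r,m)$ is called the $r$-th order nonlinearity of $w$, and no efficient way to compute it is known even for $r=2$~\cite{Carlet}.

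The closest hardness result that we know of is due to Gopalan, Khot and Saket~\cite{GKS}. They showed that fitting a low-degree polynomial to a given list of point--value pairs is NP-hard, even approximately. Their list is a tiny part of $\F_2^m$ chosen by the reduction, so the result concerns punctured codes. For the codes $\RM(r,m)$ themselves, to the best of our knowledge, both NP-hardness and the complexity at any fixed order $r\ge2$ have remained open.

\paragraph{Our results and techniques}
Our main result holds already for radii that are not much larger than the minimum distance.

\begin{theorem}\label{thm:np}
\rmd{} is NP-complete. For all fixed rationals $0<\alpha<1$ and $\varepsilon>0$, it remains so on instances with $r=\lfloor\alpha m\rfloor$ and $k\le d^{1+\varepsilon}$.
\end{theorem}

For fixed $r$ there are only $2^{\Oh(m^r)}$ codewords, so exhaustive search takes quasi-polynomial time and NP-hardness is unlikely. We show that this search is optimal. The \emph{correlation} of two functions $w,P\colon\F_2^m\to\F_2$ is $\Ex_z(-1)^{w(z)+P(z)}$.

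\begin{theorem}\label{thm:order}
Assume ETH and fix $r\ge2$. Then \rmd{} of order $r$ cannot be solved in time $2^{o(m^r)}$. Moreover, no algorithm running in time $2^{o(\log^r(1/\varepsilon))}\cdot2^{\Oh(m)}$ finds, given $w$ and $\varepsilon$, a polynomial of degree at most $r$ whose correlation with $w$ is within $\varepsilon$ of the maximum.
\end{theorem}

For $r=2$, a randomized algorithm of Bri\"et and Castro-Silva~\cite{BC} solves the latter task in time $(1/\varepsilon)^{\Oh(\log(1/\varepsilon))}m^{\Oh(1)}$. Our reduction shows that its dependence on $\varepsilon$ is optimal under the randomized version of ETH.

At the other extreme, for a fixed co-order $a\ge2$, dynamic programming over syndromes takes time $2^{\Oh(m^{a-1})}$. We prove that the power of $m$ has to grow linearly with $a$.

\begin{theorem}\label{thm:coorder}
Assume ETH and fix integers $t\ge2$ and $a>2^{20}t$. Then \rmd{} of co-order $a$ cannot be solved in time $2^{o(m^t)}$.
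\end{theorem}

By padding, these two theorems cover all the orders in between.

\begin{corollary}\label{cor:all}
Assume ETH. Let $r(m)$ be computable in time $2^{\Oh(m)}$ and satisfy $2\le r(m)<m-2^{21}$ for all large $m$. Then \rmd{} for the codes $\RM(r(m),m)$ cannot be solved in time $N^{o(\log N)}$.
\end{corollary}

Our starting point is the lower bound technique of Cygan, Marx, Pilipczuk and Pilipczuk~\cite{CMPP}, which builds on~\cite{Pil}. They take $h$ groups of $s$ vertices and give each literal occurrence of a formula its own \emph{address}, consisting of one vertex from every group. In this way $sh$ vertices connect $s^h$ pairs of gadgets, and the treewidth drops to $\Oh(n^{1/h})$. We use the coordinates of $\F_2^m$ in place of these vertices. In Theorem~\ref{thm:order} an address has constant length and names a monomial. In Theorem~\ref{thm:np} it has logarithmic length and names a subcube. Then $m=\Oh(\log n)$, and the whole truth table has polynomial size.

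The new difficulty is that every position of the word counts, including the positions for which the reduction has no use. For fixed order, we fill them with a function that has almost no correlation with low-degree polynomials. A similar passage from partial to total functions occurs in circuit minimization~\cite{HOS}. For order linear in $m$ we know of no explicit function with small enough correlation, so Theorem~\ref{thm:np} needs another argument. We take a union of subcubes, each of which is a codeword, and let the received word contain half of each. Every subcube then offers a binary choice. A dimension count shows that the nearest codeword cannot leave this union.

The dimension count is in the spirit of Smolensky's method~\cite{Smo}. It is also related to~\cite{ASW,SSV}, where error patterns that are independent in degree $h$ are recovered from parity checks of degree $2h+1$. We work with checks of degree $2h$, where ties become possible.

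\paragraph{Organization of the paper}
Section~\ref{sec:prelims} collects notation and elementary tools. The simplest reduction, that of Theorem~\ref{thm:order}, is in Section~\ref{sec:order}. Theorem~\ref{thm:np} is proved in Section~\ref{sec:np}. Section~\ref{sec:coorder} refines that proof to obtain Theorem~\ref{thm:coorder} and Corollary~\ref{cor:all}. Section~\ref{sec:conc} lists what remains open.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Words and polynomials}
We write $[s]=\{1,\ldots,s\}$. A \emph{point} of $\F_2^m$ is identified with the set of coordinates at which it equals $1$. Likewise, a \emph{word} $w\colon\F_2^m\to\F_2$ is identified with the set of points at which it equals $1$. Thus $+$ is symmetric difference and $|w+c|$ is Hamming distance. For a set $T$ of coordinates, the monomial $x^T=\prod_{i\in T}x_i$ equals $1$ at $z$ exactly when $T\subseteq z$.

A set $Y$ of points is \emph{$j$-null} if $\sum_{z\in Y}f(z)=0$ for every polynomial $f$ of degree at most $j$. It is \emph{$j$-independent} if every function $Y\to\F_2$ is the restriction of such a polynomial. By linear algebra, $Y$ is $j$-independent if and only if it has no nonempty $j$-null subset. If $q$ polynomials of degree at most $j$ are linearly independent on $Y$, then $Y$ has a $j$-independent subset of size $q$.

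We use three standard facts. The first two express the duality and the minimum distance of Reed--Muller codes~\cite[Chapter~13]{MS}. The third holds because the matrix $(x^T(z))_{T,z}$ is unitriangular.
\begin{description}
\item[(F1)] The codewords of $\RM(m-a,m)$ are exactly the $(a-1)$-null sets. They include all affine subspaces of dimension $a$.
\item[(F2)] A nonempty $j$-null set has at least $2^{j+1}$ points. Hence every smaller set is $j$-independent.
\item[(F3)] Every function on $\{z:|z|\le j\}$ is the restriction of exactly one multilinear polynomial of degree at most $j$.
\end{description}

Decoding does not become easier when the order or the co-order grows.

\begin{lemma}\label{lem:pad}
Let $r\le r'$ and $p=(m'-r')-(m-r)\ge0$. Given a word $w$ on $\F_2^m$, one can compute in time $2^{\Oh(m')}$ a word $w'$ with $\dist(w',\RM(r',m'))=2^p\cdot\dist(w,\RM(r,m))$.
\end{lemma}
\begin{proof}
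We add one variable $y$ at a time. To pass to $\RM(r,m+1)$, put $w'(x,y)=w(x)$. Both halves of a codeword lie in $\RM(r,m)$, and any codeword of $\RM(r,m)$ may be used twice, so the distance doubles.

To pass to $\RM(r+1,m+1)$, put $w'(x,y)=y\,w(x)$. If $P$ has degree at most $r+1$, then $f(x)=P(x,0)+P(x,1)$ has degree at most $r$, and $|w'+P|\ge|w+f|$. Conversely, $|w'+yf|=|w+f|$ for every $f$. So the distance is unchanged.
\end{proof}

\paragraph{Exponential Time Hypothesis and parity systems}
ETH implies that \textsc{3-SAT} has no algorithm that is subexponential in the total number of variables and clauses~\cite{IPZ}. At the cost of a linear increase in size, we may assume that every variable occurs exactly three times and every clause has two or three literals, on distinct variables~\cite[Section~2]{CMPP}.

Let $\Phi$ be such a formula with $n$ variables. For every clause $C$ and every nonempty set of its literals, write down the equation over $\F_2$ stating that these literals sum to $1$. If $C$ is true, then exactly $2^{|C|-1}-1$ of its equations are violated. Otherwise all $2^{|C|}-1$ are. We call the resulting list the \emph{parity system} of $\Phi$.

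We write an equation $e$ as $\sum_{v\in e}\xi_v=\beta_e$. Let $M$ be the number of equations, let $\viol(\xi)$ be the number violated by $\xi\in\F_2^n$, and let $\opt=\min_\xi\viol(\xi)$. Then
\[
\Phi\text{ is satisfiable}\iff\opt\le\theta,\qquad\text{where }\theta=\sum_C(2^{|C|-1}-1)\le M/2.
\]
A variable $v$ lies in $d_v$ equations, where $1\le d_v\le12$, so $M\le12n$. It shares equations with at most $6$ other variables, and an equation shares variables with at most $33$ other equations. We can therefore fix greedily
\begin{itemize}
\item a $7$-coloring of the variables in which variables with a common equation have different colors, and
\item a $34$-coloring of the equations in which equations with a common variable have different colors.
\end{itemize}

\paragraph{Addresses}
An \emph{$(L,s)$-block} is a set of coordinates indexed by $[L]\times[s]$. An \emph{address} in the block is a set $\{(i,f(i)):i\in[L]\}$, where $f\colon[L]\to[s]$. There are $s^L$ addresses, each of size $L$. The usual greedy argument gives addresses with small intersections.

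\begin{lemma}\label{lem:greedy}
If $1\le u\le L$ and $n\binom Lu\le s^u$, then one can find, in time polynomial in $s^L$, $n$ addresses in an $(L,s)$-block such that any two share fewer than $u$ coordinates.
\end{lemma}
\begin{proof}
Each chosen address rules out at most $\binom Lu s^{L-u}\le s^L/n$ addresses.
\end{proof}

\section{Lower bound for fixed order}\label{sec:order}

We need a function that is nearly uncorrelated with all polynomials of degree $r$. Multiplication in a finite field is a known example~\cite{FG}. We include the proof, which is the Cauchy--Schwarz argument of Babai, Nisan and Szegedy~\cite{BNS}; see also~\cite{VW}.

\begin{lemma}\label{lem:noise}
Let $K=\F_{2^\ell}$ and let $\lambda\colon K\to\F_2$ be a nonzero linear map. For every polynomial $P$ of degree at most $r$ on $K^{r+1}=\F_2^{(r+1)\ell}$,
\[
\Bigl|\Ex_{u_0,\ldots,u_r\in K}(-1)^{\lambda(u_0u_1\cdots u_r)+P(u_0,\ldots,u_r)}\Bigr|\le(r2^{-\ell})^{1/2^{r+1}}.
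\]
\end{lemma}
\begin{proof}
Let $G$ be the function under the expectation. Applying the Cauchy--Schwarz inequality once for each argument gives
\[
|\Ex G|^{2^{r+1}}\le\Ex\prod_{\sigma\in\{0,1\}^{r+1}}G(u_{0,\sigma_0},\ldots,u_{r,\sigma_r}),
\]
where all $u_{i,0},u_{i,1}\in K$ are independent and uniform. Every monomial of $P$ misses one of the $r+1$ arguments, so $P$ cancels from the product. By multilinearity, what remains is $(-1)^{\lambda(v_0\cdots v_r)}$, where $v_i=u_{i,0}+u_{i,1}$. Averaging over $v_0$ first shows that its expectation is $\Pr[v_1\cdots v_r=0]\le r2^{-\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
We first encode the parity system of $\Phi$ by weighted constraints, and then turn the weights into a word.

Let $s=\lceil n^{1/r}\rceil$. Take one $(r,s)$-block for each color of variables, which makes $m_0=7rs$ coordinates. Give every variable $v$ its own address $A_v$ in the block of its color. For an equation $e$, put $z_e=\bigcup_{v\in e}A_v$. The intersection of $z_e$ with any block is empty or a single address, so $A_v\subseteq z_e$ if and only if $v\in e$.

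Consider the following constraints on a polynomial $f$ of degree at most $r$ on $\F_2^{m_0}$:
\begin{enumerate}
\item $f(z)=0$, with weight $M+1$, for every point $z$ with $|z|\le r$ that is none of the sets $A_v$;
\item $f(z_e)=\beta_e$, with weight $1$, for every equation $e$.
\end{enumerate}
By (F3), the polynomials satisfying all constraints of the first kind are exactly those of the form $\sum_v\xi_vx^{A_v}$. Such a polynomial has value $\sum_{v\in e}\xi_v$ at $z_e$. Hence the minimum violated weight is $\opt$.

Let $W$ be the total weight. For $x\in\F_2^{m_0}$, let $\omega(x)$ be the weight of the constraints demanding $f(x)=0$ minus the weight of those demanding $f(x)=1$. Then $|\omega(x)|\le M+1$ and
\begin{equation}\label{eq:weighted}
\max_{\deg f\le r}\ \sum_x\omega(x)(-1)^{f(x)}=W-2\,\opt.
\end{equation}

Let $B=2^b$ be the least power of two with $B\ge M+1$, and put
\[
\gamma=2^{-m_0}/B,\qquad\ell=2^{r+1}(m_0+2b+3)+r,\qquad K=\F_{2^\ell}.
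\]
With this $\ell$, the bound of Lemma~\ref{lem:noise} is at most $\gamma/(8B)$. Fix a linear surjection $\pi\colon K\to\F_2^{b+1}$. For each $x$, choose $\varphi_x\colon\F_2^{b+1}\to\{-1,1\}$ that equals $1$ on exactly $B+\omega(x)$ of its $2B$ arguments. Its mean is $\omega(x)/B$. Define the word $w$ on $\F_2^{m_0}\times K^{r+1}$ by
\[
(-1)^{w(x,u)}=\varphi_x\bigl(\pi(u_0u_1\cdots u_r)\bigr).
\]
It has $m=m_0+(r+1)\ell=\Oh(n^{1/r})$ variables and can be written down in time $2^{\Oh(m)}=2^{o(n)}$.

\begin{claim}
The maximum correlation of $w$ with a polynomial of degree at most $r$ differs from $\gamma(W-2\,\opt)$ by at most $\gamma/4$.
\end{claim}
\begin{proof}
Let $P(x,u)$ have degree at most $r$, and expand each $\varphi_x$ in characters. There are fewer than $2B$ nontrivial characters, with coefficients of absolute value at most $1$. By Lemma~\ref{lem:noise}, applied for each fixed $x$, their total contribution to the correlation has absolute value at most $2B\cdot\gamma/(8B)=\gamma/4$. The trivial character contributes
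\[
\gamma\cdot\Ex_u\sum_x\omega(x)(-1)^{P(x,u)}.
\]
By~\eqref{eq:weighted}, applied for each fixed $u$, this is at most $\gamma(W-2\,\opt)$. Equality holds for a suitable $P$ that does not depend on $u$.
\end{proof}

So if $\Phi$ is unsatisfiable, every polynomial has correlation less than $\gamma(W-2\theta-1)$ with $w$. If $\Phi$ is satisfiable, every polynomial within $\varepsilon=\gamma/2$ of the maximum exceeds this threshold. The correlation of $w$ and $P$ equals $1-2|w+P|/2^m$, so the threshold translates into a radius $k$. Both $m^r$ and $\log^r(1/\varepsilon)$ are $\Oh(n)$. Hence either algorithm in the statement would decide $\Phi$ in time $2^{o(n)}$.
\end{proof}

\section{NP-hardness of \rmd{}}\label{sec:np}

In this section and the next, the co-order is an odd number $a=2h+1$. By (F1), the codewords are then the $2h$-null sets.

\subsection{The dimension count}

The following lemma compares two error patterns with the same syndrome. If the first is independent and lies in the zero set of a polynomial of low degree, then the second can leave that zero set only by being larger.

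\begin{lemma}\label{lem:count}
Let $E$ be $h$-independent and let $E+E'$ be $2h$-null. Let $g$ be a polynomial of degree at most $\delta\le h$ that vanishes on $E$, and put $Y=\{z\in E':g(z)=1\}$. Then
\begin{enumerate}
\item $Y$ is $(2h-\delta)$-null, and
\item $|E'|\ge|E|+|U|$ for every $(h-\delta)$-independent set $U\subseteq Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
A polynomial of degree at most $2h$ has the same sum over $E$ and over $E'$. If $\deg f\le2h-\delta$, this gives $\sum_Yf=\sum_{E'}gf=\sum_Egf=0$, which is the first assertion.

For $z\in E$, let $p_z$ have degree at most $h$ and restrict on $E$ to the indicator of $z$. For $y\in U$, let $q_y$ have degree at most $h-\delta$ and restrict on $U$ to the indicator of $y$. It suffices to show that the $|E|+|U|$ polynomials $p_z$ and $gq_y$ are linearly independent on $E'$. Suppose that
\[
f=\sum_{z\in E}\lambda_zp_z+\sum_{y\in U}\lambda'_y\,gq_y
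\]
vanishes on $E'$. As $\deg f\le h$, for every $z\in E$ we have $0=\sum_{E'}fp_z=\sum_Efp_z=f(z)=\lambda_z$. Evaluating $f$ at $y\in U$ now gives $\lambda'_y=0$.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
A codeword is a certificate, so the problem is in NP. For hardness we start from the parity system of $\Phi$. We may assume that $\varepsilon\le1$. Put
\[
t=\lceil\varepsilon^{-1}\log_2(12n)\rceil,\qquad h=40t,\qquad a=2h+1.
\]

\medskip\noindent\textbf{The subcubes.}
The coordinates are a special coordinate $0$, one $(t,2)$-block for each of the $34$ colors of equations, and one $(80t,128)$-block. Thus $m=\Oh(\log n)$.

Give every equation $e$ its own address $z_e$ in the block of its color; this is possible since $2^t\ge M$. Give the variables addresses in the last block that pairwise share fewer than $5t$ coordinates. Lemma~\ref{lem:greedy} finds them in polynomial time, because $n\binom{80t}{5t}\le2^t(16\mathrm e)^{5t}\le128^{5t}$.

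For a variable $v$, let $A_v$ consist of the coordinate $0$, the sets $z_e$ for all $e\ni v$, and $(80-d_v)t$ elements of the address of $v$. The equations containing $v$ have different colors. Hence
\[
|A_v|=a,\qquad|A_v\cap A_{v'}|\le17t\ \text{ for }v\ne v',\qquad z_e\subseteq A_v\iff v\in e.
\]
Let $F_v=\{z:z\subseteq A_v\}$ and $S=\bigcup_vF_v$. By (F1), $c_\xi=\sum_v\xi_vF_v$ is a codeword of $\RM(m-a,m)$ for every $\xi\in\F_2^n$.

\begin{claim}\label{cl:inside}
Every codeword $c\subseteq S$ equals $c_\xi$ for some $\xi$.
\end{claim}
\begin{proof}
Let $\xi_v$ be the value of $c$ at the point $A_v$. Then $c+c_\xi$ is a codeword all of whose points have size at most $2h$. If it were nonempty and $z$ were an inclusion-maximal point in it, then $x^z$ would have sum $1$ over it. This contradicts (F1).
\end{proof}

\noindent\textbf{The received word.}
Call two points \emph{twins} if they differ only in the coordinate $0$. Each $F_v$ is closed under taking twins, so $c_\xi$ takes equal values on twins. Let $Z$ consist of the points that lie in at least two subcubes $F_v$, the points $z_e$, and the twins of the latter. Then $Z$ is closed under taking twins, and
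\[
|Z|\le\tbinom n2\,2^{17t}+2M\le2^{19t}.
\]
The sets $Q_v=F_v\setminus Z$ partition $S\setminus Z$, and $c_\xi$ is constant on each of them.

Let $E=\{z\in S:|z|\le h\}$. This set is $h$-independent by (F3). It contains $Z$, and it contains exactly half of each $F_v$. We obtain the word $w\subseteq S$ by modifying $E$ slightly.
\begin{enumerate}
\item On $z_e$ and on its twin, $w$ has value $\beta_e$.
\item From every other pair of twins in $Z$, the word $w$ contains exactly one point.
\item In $Q_v$, the word $w$ consists of $E\cap Q_v$ and any $|F_v\cap Z|/2$ further points. This is exactly half of $Q_v$.
\end{enumerate}
Consequently,
\begin{equation}\label{eq:close}
|w+E|\le|Z|+n|Z|/2\le2^{20t}.
\end{equation}
The words $w$ and $c_\xi$ differ on half of each $Q_v$ and on half of each pair of the second kind. On the pair of $z_e$ they differ twice if $\xi$ violates $e$, and not at all otherwise. Therefore
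\begin{equation}\label{eq:cost}
|w+c_\xi|=|S|/2-M+2\,\viol(\xi).
\end{equation}

\begin{claim}\label{cl:confined}
Every codeword $c$ with $|w+c|\le|w|$ is contained in $S$.
\end{claim}
\begin{proof}
Put $E'=E+c$. Using~\eqref{eq:close} twice, we get $|E'|\le|E|+2^{20t+1}$.

Suppose that $c$ has a point $z\notin S$. Then $z\in E'$. Let $T$ be a minimal subset of $z$ that is not in $S$. If $i,i'$ are distinct elements of $T$, then $T\setminus\{i\}\subseteq A_v$ and $T\setminus\{i'\}\subseteq A_{v'}$ for some $v,v'$, and $v\ne v'$ since $T\notin S$. Hence $|T|\le\delta:=17t+2$.

The monomial $g=x^T$ vanishes on $S$ and equals $1$ at $z$. So the set $Y$ of Lemma~\ref{lem:count} is nonempty and $(2h-\delta)$-null. By (F2), it has a subset $U$ of size $2^{h-\delta}$, and this subset is $(h-\delta)$-independent. The lemma gives $|E'|\ge|E|+2^{23t-2}$. As $t\ge2$, this is a contradiction.
\end{proof}

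The zero word is a codeword, so Claim~\ref{cl:confined} applies to every codeword nearest to $w$. Together with Claim~\ref{cl:inside} and~\eqref{eq:cost}, it yields
\[
\dist(w,\RM(m-a,m))=|S|/2-M+2\,\opt.
\]
Thus $\Phi$ is satisfiable if and only if this distance is at most $k=|S|/2-M+2\theta$. Since $2^m=n^{\Oh(1)}$, the reduction takes polynomial time.

It remains to meet the two restrictions in the statement. We have $d=2^a$ and $n\le2^{\varepsilon t}\le d^\varepsilon$, so $k\le|S|/2\le nd\le d^{1+\varepsilon}$. Choose $m'=\Oh(m)$ such that $r'=\lfloor\alpha m'\rfloor$ satisfies $r'\ge m-a$ and $m'-r'\ge a$, and apply Lemma~\ref{lem:pad}. This multiplies $k$ and $d$ by the same power of two, which preserves the inequality.
\end{proof}

\section{Lower bound for fixed co-order}\label{sec:coorder}

In Claim~\ref{cl:confined}, a single point outside $S$ costs more than could be saved in the whole instance. This is no longer true when $h$ is a constant. We now arrange that only a bounded amount can be saved per variable, independently of $h$. We then show that the cost of leaving $S$ grows with the number of variables affected.

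\subsection{Independent subsets of null sets}

The next lemma is an elementary relative of Kneser's theorem for products of codes~\cite{MZ}.

\begin{lemma}\label{lem:growth}
Let $\rho\ge1$ be an integer. If $Y$ is $\rho(j+1)$-null and has a $j$-independent subset of size $q$, then it has a $\rho(j+1)$-independent subset of size $\rho q$.
\end{lemma}
\begin{proof}
We first show that for every $j$-independent set $I$ and every point $z$, some polynomial of degree at most $j+1$ equals $1$ at $z$ and vanishes on $I\setminus\{z\}$. This is clear if $I\cup\{z\}$ is $j$-independent. Otherwise $z\notin I$, and $I'\cup\{z\}$ is $j$-null for some nonempty $I'\subseteq I$. Pick $y\in I'$ and a polynomial of degree at most $j$ that restricts on $I$ to the indicator of $y$. It equals $1$ at $z$. Multiply it by an affine function that is $1$ at $z$ and $0$ at $y$.

Taking products of such polynomials, we see that a union of $i$ sets, each $j$-independent, is $i(j+1)$-independent. So it suffices to find $\rho$ disjoint $j$-independent subsets of $Y$, each of size $q$.

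Suppose that $i<\rho$ of them have been found, and let $U$ be their union. Let $f$ have degree at most $j$ and vanish on $Y\setminus U$. For $z\in U$, let $p_z$ have degree at most $i(j+1)$ and restrict on $U$ to the indicator of $z$. Then $0=\sum_Yfp_z=f(z)$, so $f$ vanishes on all of $Y$. Hence polynomials of degree at most $j$ that are linearly independent on $Y$ remain so on $Y\setminus U$. This gives the next subset.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:coorder}]
By Lemma~\ref{lem:pad} we may assume that $a=2h+1$, where $h=2^{19}t$. Put
\[
s=\lceil(12n)^{1/t}\rceil,\qquad j=13t,\qquad\delta=13t+2.
\]

\medskip\noindent\textbf{The subspaces.}
A point is now a pair $(x,y)$ of a \emph{head} and a \emph{tail}. The head coordinates are a special coordinate $0$ and one $(t,s)$-block for each color of equations. The tail coordinates are one $(2h,2^{2h}s)$-block for each color of variables. Thus $m=\Oh(n^{1/t})$.

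Give every equation $e$ its own address $z_e$ in the block of its color. For a variable $v$, let $\Pi_v$ consist of the heads $\bigcup_{e\in J}z_e$, with or without the coordinate $0$, where $J$ ranges over the odd-size sets of equations containing $v$. This is an affine subspace of dimension $d_v\le12$. A head in $\Pi_v$ determines $J$, since it meets each block in at most one address. Hence $z_e\in\Pi_v$ if and only if $v\in e$. Moreover, $\Pi_v$ meets $\Pi_{v'}$ only if $v$ and $v'$ share an equation.

Call a head \emph{light} if it has at most $12t+1$ elements. All heads in the sets $\Pi_v$ are light. For a light head $x$, let $\chi_x$ be the polynomial of degree at most $12t+1$ in the head coordinates that is $1$ at $x$ and $0$ at all other light heads. It exists by (F3).

Using Lemma~\ref{lem:greedy}, give every variable an address in the tail block of its color, so that any two share fewer than $t$ coordinates. Let $A_v$ consist of $a-d_v$ elements of the address of $v$. For $v\ne v'$ we then have
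\begin{equation}\label{eq:apart}
|A_v\cap A_{v'}|<t,\qquad\text{and}\qquad\Pi_v\cap\Pi_{v'}=\emptyset\ \text{ or }\ A_v\cap A_{v'}=\emptyset.
\end{equation}
Let $F_v=\{(x,y):x\in\Pi_v,\ y\subseteq A_v\}$, which is an affine subspace of dimension $a$. As before, put $S=\bigcup_vF_v$ and $c_\xi=\sum_v\xi_vF_v$. Let $Z$ be the set of points of $S$ with empty tail, and let $Q_v=F_v\setminus Z$. By~\eqref{eq:apart}, the sets $Q_v$ partition $S\setminus Z$.

Choose $d_v$ head coordinates that parametrize $\Pi_v$. Together with $A_v$ they form the \emph{local coordinates} of $F_v$, which identify it with $\F_2^a$. A \emph{local monomial} of $F_v$ is a product of local coordinates that includes at least one tail coordinate.

\begin{claim}\label{cl:extend}
For every local monomial $\mu$ of $F_v$ there is a polynomial $\widetilde\mu$ of degree at most $\max(\deg\mu,j)$ that equals $\mu$ on $Q_v$ and vanishes on $S\setminus Q_v$.
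\end{claim}
\begin{proof}
Write $\mu=\varphi(x)y^T$ with $\emptyset\ne T\subseteq A_v$. If $|T|\ge t$, then $\mu$ itself works, by the first part of~\eqref{eq:apart}. Otherwise take $\widetilde\mu=y^T\sum_{x\in\Pi_v}\varphi(x)\chi_x$. It has degree at most $13t$, and it vanishes on every other $F_{v'}$ by the second part of~\eqref{eq:apart}.
\end{proof}

\begin{claim}\label{cl:cut}
For every point outside $S$, some polynomial of degree at most $\delta$ equals $1$ at this point and vanishes on $S$.
\end{claim}
\begin{proof}
Let $(x_0,y_0)\notin S$. If $x_0$ is not light, take the product of $12t+2$ of its coordinates. If it is light and lies in no $\Pi_v$, take $\chi_{x_0}$. Otherwise, the sets $A_v$ with $x_0\in\Pi_v$ are pairwise disjoint, and none contains $y_0$. So some $T\subseteq y_0$ with $|T|\le2$ is contained in none of them, and we take $\chi_{x_0}y^T$.
\end{proof}

\noindent\textbf{The received word.}
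Let $L_v$ be the set of points of $Q_v$ that have at most $h$ local coordinates equal to $1$. These points correspond to the local monomials of degree at most $h$, and the matrix of values is unitriangular. By Claim~\ref{cl:extend}, the union $L=\bigcup_vL_v$ is therefore $h$-independent. Note that $|L_v|=2^{2h}-|\Pi_v|=|Q_v|/2-|\Pi_v|/2$.

Define $w\subseteq S$ as in Section~\ref{sec:np}. It has value $\beta_e$ on $(z_e,\emptyset)$ and on its twin. It contains one point from every other pair of twins in $Z$. In $Q_v$ it consists of $L_v$ and $|\Pi_v|/2\le2^{11}$ further points. Equation~\eqref{eq:cost} holds for the same reasons as before.

\medskip\noindent\textbf{Rounding a codeword.}
Let $c_0$ be any codeword. We find $\xi$ such that $|w+c_\xi|\le|w+c_0|$.

Call $v$ \emph{dirty} if $c_0$ is not constant on $Q_v$. Put $\xi_v=0$ for dirty $v$, and otherwise let $\xi_v$ be the value of $c_0$ on $Q_v$. Let $c=c_0+c_\xi$ and $w'=w+c_\xi$. Then $c$ meets $Q_v$ only if $v$ is dirty, and in that case $w'$ agrees with $w$ on $Q_v$. Since $w+c_0=w'+c$, our goal is the inequality
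\begin{equation}\label{eq:goal}
|c|\ge2|c\cap w'|.
\end{equation}
Call a point of $c\cap Z$ \emph{stray} if it lies in no $F_v$ with $v$ dirty. Let $q$ be the number of dirty variables plus the number of stray points.

\begin{claim}\label{cl:outside}
The set $c\setminus S$ has a $j$-independent subset of size $q$.
\end{claim}
\begin{proof}
To each dirty variable and each stray point we assign a pair of polynomials $f,f'$, of degrees at most $j$ and $2h-j$ respectively.

For a stray point $(x,\emptyset)$, take $f=f'=\chi_x$. No other point of $c\cap S$ has head $x$. Indeed, such a point would lie in $Q_v$ for a dirty $v$, and then $(x,\emptyset)\in F_v$. So on $c\cap S$ both polynomials equal the indicator of the stray point.

For a dirty $v$, pick two points of $Q_v$ of which exactly one is in $c$. The indicator of this pair on $F_v$ has even weight, so it has degree at most $a-1=2h$ in the local coordinates. It vanishes when the tail is empty, so it is a sum of local monomials. One of them, say $\mu=\varphi(x)y^T$, has sum $1$ over $c\cap Q_v$.

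We can write $\mu=\mu_1\mu_2$ as functions, with local monomials of degrees at most $j$ and $2h-j$. If $|T|>j$, let $\mu_1$ consist of $j$ tail coordinates of $\mu$ and let $\mu_2$ be the rest. Otherwise take $\mu_1=y^T$ and $\mu_2=\mu$, whose degree is at most $j+12$. Put $f=\widetilde\mu_1$ and $f'=\widetilde\mu_2$. Both vanish on $S\setminus Q_v$.

Number the pairs as $(f_i,f'_i)$ for $i\in[q]$. Different pairs have disjoint supports on $c\cap S$. Hence $\sum_{c\cap S}f_if'_{i'}$ is $1$ for $i=i'$ and $0$ otherwise. As $c$ is $2h$-null, the sums over $c\setminus S$ have the same values. So $f_1,\ldots,f_q$ are linearly independent on $c\setminus S$.
\end{proof}

Put $E=c\cap L$ and $E'=c\setminus E$. A point of $c\cap w'$ outside $E$ is of one of three kinds. It is stray, or it is one of the at most $2^{12}$ points of $F_v\cap Z$ for a dirty $v$, or it is one of the at most $2^{11}$ further points of $w$ in $Q_v$ for a dirty $v$. Thus
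\begin{equation}\label{eq:gain}
|c\cap w'|\le|E|+2^{13}q.
\end{equation}

Choose $g$ uniformly from the space of polynomials of degree at most $\delta$ that vanish on $S$. By Claim~\ref{cl:cut}, it equals $1$ at any given point outside $S$ with probability $1/2$. Since $c\setminus S\subseteq E'$, Claim~\ref{cl:outside} lets us fix $g$ so that $Y=\{z\in E':g(z)=1\}$ has a $j$-independent subset of size at least $q/2$.

By Lemma~\ref{lem:count}, the set $Y$ is $(2h-\delta)$-null. We have $2^{15}(j+1)\le h-\delta$, so Lemma~\ref{lem:growth} with $\rho=2^{15}$ gives an $(h-\delta)$-independent subset of $Y$ of size at least $2^{14}q$. The second part of Lemma~\ref{lem:count} and~\eqref{eq:gain} now give
\[
|c|=|E|+|E'|\ge2|E|+2^{14}q\ge2|c\cap w'|,
\]
which is~\eqref{eq:goal}.

We conclude that $\dist(w,\RM(m-a,m))=|S|/2-M+2\,\opt$. The word $w$ is built in time $2^{\Oh(m)}=2^{o(n)}$, and $m^t=\Oh(n)$. A decoder with running time $2^{o(m^t)}$ would therefore decide $\Phi$ in time $2^{o(n)}$.
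\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
From $\Phi$, build an instance of order $2$ as in Section~\ref{sec:order}, and an instance of co-order $2^{21}+1$ as above with $t=2$. Let $m=\Oh(\sqrt n)$ be at least twice the number of variables in each of them. If $r(m)\le m/2$, then Lemma~\ref{lem:pad} turns the first instance into an equivalent one for $\RM(r(m),m)$. Otherwise it does so for the second. Running time $N^{o(\log N)}=2^{o(m^2)}$ would thus contradict ETH.
\end{proof}

\section{Conclusions and open problems}\label{sec:conc}

We have shown that decoding binary Reed--Muller codes is NP-complete, and we have determined its complexity at every fixed order under ETH. The picture at fixed co-order is incomplete. Co-orders up to $3$ are easy, and co-orders above $2^{21}$ are hard. We did not optimize the latter constant, but our argument does not reach co-order $4$. That case is of particular interest because of its connection with minimizing the number of $T$ gates in quantum circuits~\cite{AM}. Does it admit an algorithm polynomial in $N$? More generally, is $2^{\Theta(m^{a-1})}$ the right running time for every co-order $a\ge4$?

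Our reductions produce only a small relative gap in the distance. Is it NP-hard to approximate the distance to $\RM(r,m)$ within some constant factor? And does Theorem~\ref{thm:np} remain true for $k=\Oh(d)$?

\end{document}
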